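\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Et}{\widetilde E}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Cyclotomic division fields]{Elliptic curves with cyclotomic division fields of prime power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$, and let $n\geq 2$. The division field $K(E[n])$ always contains $\Q(\zeta_n)$. Gonz\'alez-Jim\'enez and Lozano-Robledo showed that, for $K=\Q$, the two fields can be equal only if $n=2,3,4$, or $5$. We prove that the same list is complete for arbitrary $K$ when $n$ is a prime power or twice a prime power. In particular, for every prime $p\geq 7$, the only points of the modular curve $X(p)$ over $\Q(\zeta_p)$ are the cusps. This settles a problem studied by Merel, whose answer was known for $p<1000$.
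\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$, let $n\geq 2$, and let $K(E[n])$ be the field generated over $K$ by the $n$-torsion points of $E$. Because of the Weil pairing, this field contains a primitive $n$-th root of unity $\zeta_n$. In this article we ask for which $n$ it can contain nothing more, that is, when the equality $K(E[n])=\Q(\zeta_n)$ is possible. The following curves over $\Q$ are examples (see \cite{GL} for the last two):
\begin{itemize}
\item ($n=2$) $y^2=x^3-x$,
\item ($n=3$) $x^3+y^3=1$,
\item ($n=4$) $y^2+xy+y=x^3+x^2-10x-10$,
\item ($n=5$) $y^2+y=x^3-x^2-10x-20$.
\end{itemize}

The first assertion of the main theorem of Gonz\'alez-Jim\'enez and Lozano-Robledo \cite[Theorem 1.1]{GL} is that no other $n$ occurs when $K=\Q$. Their proof uses the classification of rational isogenies, which is not available over general number fields. For a fixed field $K$, Allen and Genao \cite{AG} have bounded the primes $p$ with $K(E[p])=K(\zeta_p)$, and Kim \cite{kim} has bounded those with $K(E[p])/K$ abelian, when $K$ has no rationally defined complex multiplication. These bounds depend on $K$, whereas in our problem $K$ may be $\Q(\zeta_n)$ itself. For prime $n=p$ the problem was taken up by Merel \cite{merel}. His work, together with that of Halberstadt, Merel and Stein \cite{MS}, and Rebolledo \cite{rebolledo}, excludes the primes $7\leq p<1000$, largely by means of a criterion that is checked by computer for each $p$.

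Our main result excludes all primes $p\geq 7$. More generally, it removes the hypothesis $K=\Q$ from the assertion of \cite{GL} whenever $\Q(\zeta_n)$ has prime power conductor.

\begin{thm}\label{thm-main}
Let $n\geq 2$ be a prime power or twice a prime power. There exist a number field $K$ and an elliptic curve $E/K$ with $K(E[n])=\Q(\zeta_n)$ if and only if $n=2,3,4$, or $5$.
\end{thm}

\begin{cor}\label{cor-main}
Let $p\geq 7$ be a prime. Then every point of $X(p)$ over $\Q(\zeta_p)$ is a cusp, and an elliptic curve over $\Q(\zeta_p)$ has at most two Galois-stable subgroups of order $p$.
\end{cor}

The hardest case of Theorem \ref{thm-main} is that of ordinary reduction above $p$. There we prove a statement that holds over fields of arbitrarily large degree.

\begin{thm}\label{thm-ord}
Let $p\geq 7$ be a prime, and let $L$ be a number field of degree prime to $p$ in which $p$ is totally ramified. If $E/L$ is an elliptic curve with potentially good ordinary reduction at the prime above $p$, then $L(E[p])\neq L$.
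\end{thm}

The method also applies to some other levels, such as $3\cdot 2^k$ and $5\cdot 2^k$ for $k\geq 2$, and $3\cdot 5^k$ for $k\geq 1$.

\begin{thm}\label{thm-other}
Let $n=mp^k$, where $m\geq 3$, $k\geq 1$, and $p\nmid m$ is a prime that generates $(\Z/m\Z)^\times$. If $mp^{k/2}>1+p^{\varphi(m)/2}$, then $K(E[n])\neq\Q(\zeta_n)$ for every elliptic curve $E$ over every number field $K$.
\end{thm}

We expect Theorem \ref{thm-main} to hold for all $n\geq 2$, but we do not prove this. The smallest level not covered here is $n=21$. We also do not extend the second assertion of \cite[Theorem 1.1]{GL}, which concerns abelian division fields.

As in \cite{merel}, we argue according to the reduction of $E$ above $p$. Supersingular reduction is excluded by a local computation. For multiplicative reduction we use a quotient of rank zero of a modular Jacobian, following Mazur \cite{mazur2} and Merel. A finite Fourier transform over $n$ points of $X_0(n^2)$ allows us to work with a single newform, so no non-vanishing theorem for twisted $L$-functions is needed. For ordinary reduction we construct, from the $x$-coordinates of the $p$-torsion points, numbers that generate $p$-th powers of ideals. They are essentially values of the modular units of \cite{KL}. We then derive congruences in the manner of Kummer's criteria for the first case of Fermat's last theorem. Only the Bernoulli numbers $B_2$ and $B_4$ intervene, so irregular primes cause no difficulty; Herbrand's theorem for $B_2$ plays a similar role in \cite[III, \S5]{mazur1}. The congruences turn out to force the reduction of $E$ to be singular.

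Section \ref{sec-prior} collects the results that we quote. Supersingular and multiplicative reduction are treated in Section \ref{sec-prelim}. Theorem \ref{thm-ord} is proved in Section \ref{sec-ord}, and the remaining statements in Section \ref{sec-main}.

\section{Prior literature}\label{sec-prior}

Three small levels are covered by the classification of torsion subgroups over quadratic and quartic fields.

\begin{thm}[Kenku, Momose, \cite{KeMo}; Kamienny, \cite{kami}; Derickx, Najman, \cite{DN}]\label{thm-small}
No elliptic curve over a quadratic field has all its $6$-torsion rational. No elliptic curve over a quartic field has all its $8$-torsion rational, or all its $10$-torsion rational.
\end{thm}

Next we recall the basic facts on reduction. We write $\Gm/q^{\Z}$ for the Tate curve with parameter $q$.

\begin{prop}[Serre, Tate, \cite[\S2]{ST}; Tate, see {\cite[V.3, V.5]{silverman2}}]\label{prop-local}
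Let $F$ be a finite extension of $\Q_\ell$, and let $E/F$ be an elliptic curve.
\begin{enumerate}
\item Suppose that $j(E)$ is integral, and let $\Et$ be the reduction of $E$ over $\overline F$. The inertia group of $F$ acts on $\Et$ through a group $\Phi$ of automorphisms, compatibly with the reduction map. The curve $E$ acquires good reduction over an extension of ramification index $|\Phi|$, and it has good reduction over $F$ if $\Phi$ is trivial. Moreover, $|\Phi|\leq 24$, $12$, or $6$, according as $\ell=2$, $\ell=3$, or $\ell\geq 5$.
\item Suppose that $j(E)$ is not integral. Then $E$ is the twist of a Tate curve $\Gm/q^{\Z}$ by a character of order at most $2$. On the Tate curve,
\begin{equation}\label{eq-theta}
x(u)-x(w)=-w\,\frac{\theta(uw)\theta(u/w)}{\theta(u)^2\theta(w)^2},
\end{equation}
where $\theta(u)=(1-u)\prod_{i\geq 1}(1-q^iu)(1-q^i/u)(1-q^i)^{-2}$.
\end{enumerate}
\end{prop}

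We need two results on the modular curves $X_0(N)$.

\begin{prop}[{see \cite[Chapters 8, 10]{KM}}]\label{prop-cusp}
The curve $X_0(N)$ has a model over $\Z$ that is smooth along the cusp $\infty$, with formal completion $\operatorname{Spf}\Z[[q]]$ there. For $q\in\overline{\Q}_p$ with $0<|q|<1$, the corresponding point $z(q)\in X_0(N)(\overline{\Q}_p)$ is the class of $(\Gm/q^{\Z},\mu_N)$.
\end{prop}

\begin{thm}[Kolyvagin, Logachev, \cite{KoLo}; see also {\cite[Corollary 14.3]{kato}}]\label{thm-rank}
Let $f$ be a newform of weight $2$ for $\Gamma_0(N)$, and let $A_f$ be the associated quotient of $J_0(N)$. If $L(f,1)\neq 0$, then $A_f(\Q)$ is finite.
\end{thm}

Finally, let $p$ be an odd prime. We write $\sigma_a$ for the automorphism $\zeta_p\mapsto\zeta_p^a$ of $\Q(\zeta_p)$. If $V$ is an $\F_p$-vector space with an action of $\Gal(\Q(\zeta_p)/\Q)$, then $V^{(i)}$ denotes the subspace on which every $\sigma_a$ acts as $a^i$.

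\begin{thm}[Kummer; Herbrand; see {\cite[Proposition 1.5, Theorem 6.17]{wash}}]\label{thm-herbrand}
Let $U$ and $\operatorname{Cl}$ be the unit group and the class group of $\Q(\zeta_p)$, and let $i$ be odd with $3\leq i\leq p-2$. Then $(U/U^p)^{(i)}=0$. If $p$ does not divide the numerator of the Bernoulli number $B_{p-i}$, then also $\operatorname{Cl}[p]^{(i)}=0$.
\end{thm}

\section{Preliminary results}\label{sec-prelim}

We first observe that rational torsion excludes most cases of additive reduction.

\begin{lemma}\label{lem-semistable}
Let $F$ be a finite extension of $\Q_\ell$, let $n\geq 3$, and let $E/F$ be an elliptic curve with $E[n]\subseteq E(F)$.
\begin{enumerate}
\item If $j(E)$ is integral and $\Et[n]$ has more than four geometric points, then $E$ has good reduction over $F$, and all points of $\Et[n]$ are rational over the residue field.
\item If $j(E)$ is not integral, then $E\cong\Gm/q^{\Z}$ over $F$, and $q=t^n$ for some $t\in F$.
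\end{enumerate}
\end{lemma}

\begin{proof}
(1) Reduction maps $E[n]$ onto $\Et[n]$, so every $\gamma\in\Phi$ fixes $\Et[n]$. An automorphism $\gamma\neq 1$ fixes at most $\deg(\gamma-1)\leq 4$ points. Hence $\Phi$ is trivial. The last claim follows from the same surjectivity.

(2) We have $\zeta_n\in F$. Thus $\Gal(\overline F/F)$ acts on the image of $\mu_n$ in $E[n]$ through the twisting character, which must therefore be trivial. If $t^n=q$, then $t$ defines a point of $E[n]$. So $\sigma(t)/t\in\mu_n\cap q^{\Z}=\{1\}$ for all $\sigma\in\Gal(\overline F/F)$.
\end{proof}

\begin{prop}\label{prop-ss}
Let $n=mp^k$ with $p\nmid m$ and $k\geq 1$. Assume either that $m\geq 3$, or that $p^k\geq 7$ and $p^k\neq 8$. Let $E/\Q(\zeta_n)$ be an elliptic curve with $E[n]\subseteq E(\Q(\zeta_n))$. Then $E$ does not have potentially supersingular reduction at any prime above $p$.
\end{prop}

\begin{proof}
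Suppose that it does. Let $F$ be the completion at that prime, with valuation normalized by $v(p)=1$. Choose a Weierstrass model with good reduction over an extension of $F$ of ramification index $e=|\Phi|$. All of $E[p^k]$ lies in the formal group of this model. Write $T(R)$ for the parameter of a non-zero point $R\in E[p^k]$. Since $F$ has ramification index $p^{k-1}(p-1)$,
\begin{equation}\label{eq-lower}
v(T(R))\geq \frac{1}{e\,p^{k-1}(p-1)}.
\end{equation}
The power series $[p^k](T)/[p^{k-1}](T)$ has constant term $p$, and its zeros are the parameters of the $p^{2k-2}(p^2-1)$ points of exact order $p^k$. By the Weierstrass preparation theorem, their valuations add up to $1$. Hence
\[
e\geq p^{k-1}(p+1).
\]
If $m\geq 3$, then $e=1$ by Lemma \ref{lem-semistable}, a contradiction. Otherwise the residue field of $F$ is $\F_p$. The bounds for $|\Phi|$ in Proposition \ref{prop-local} then leave only $(p^k,e)=(9,12)$ and $(16,24)$.

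In these two cases \eqref{eq-lower} is an equality for every point of exact order $p^k$. If $R$ has order $p$, then Weierstrass preparation for $[p^{k-1}](T)-T(R)$ shows that $v(T(R))$ is the sum of the $v(T(R'))$ with $p^{k-1}R'=R$. So $v(T(R))$ is the same for all non-zero $R\in E[p]$. Fix one such point $R_0$. Then $R\mapsto T(R)/T(R_0)$ reduces to an injective homomorphism $E[p]\to\overline{\F}_p$.

Now $x(R)/x(R_0)$ has the same reduction as $(T(R_0)/T(R))^2$. It follows that the differences $x(R)-x(R')$, for non-zero $R\neq\pm R'$ in $E[p]$, all have the same valuation. This property is preserved by a change of Weierstrass model. In a model over $F$, we obtain four (if $p=3$) or three (if $p=2$) elements of $F$ whose pairwise differences have the same valuation. This is impossible, because the residue field has only $p$ elements.
\end{proof}

\begin{lemma}\label{lem-newform}
For every $n\geq 6$ there is a newform $f$ of weight $2$, trivial character, and level dividing $n^2$, such that $L(f,1)\neq 0$.
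\end{lemma}

\begin{proof}
The curve $X_0(N)$ has positive genus for $N>25$, so the divisor $(0)-(\infty)$ on $X_0(n^2)$ is not principal. By Abel's theorem, $\int_0^{i\infty}h(\tau)\,d\tau\neq 0$ for some $h\in S_2(\Gamma_0(n^2))$. This space is spanned by forms $f(d\tau)$, with $f$ a newform of level dividing $n^2$, and the integral of $f(d\tau)$ is a multiple of $L(f,1)$.
\end{proof}

\begin{prop}\label{prop-mult}
Let $n\geq 6$, and let $p$ be a prime divisor of $n$ such that $L=\Q(\zeta_n)$ has only one prime $\pp$ above $p$. If $E/L$ is an elliptic curve with $E[n]\subseteq E(L)$, then $j(E)$ is integral at $\pp$.
\end{prop}

\begin{proof}
Suppose not. Put $\zeta=\zeta_n$ and $F=L_\pp$. By hypothesis,
\[
\Gal(F/\Q_p)=\Gal(L/\Q)=\{\sigma_a: a\in(\Z/n\Z)^\times\},\qquad \sigma_a(\zeta)=\zeta^a.
\]
By Lemma \ref{lem-semistable}, we have $E\cong\Gm/q^{\Z}$ over $F$, where $q=t^n$, $t\in F$, and $0<|t|<1$. Let $M,Q\in E[n]\subseteq E(L)$ correspond to $\zeta$ and $t$. For $b\in\Z/n\Z$, consider the isogeny over $L$
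\[
E/\langle Q+bM\rangle\longrightarrow E\longrightarrow E/\langle M\rangle,
\]
where the first arrow is dual to the quotient map. Over $F$ it becomes
\[
\Gm/(\zeta^bt)^{\Z}\longrightarrow\Gm/q^{\Z}\longrightarrow\Gm/q^{n\Z},
\]
with both arrows given by $u\mapsto u^n$. Its kernel is $\mu_{n^2}$. Hence the point $z(\zeta^bt)$ of Proposition \ref{prop-cusp} belongs to $X_0(n^2)(L)$.

Let $f=\sum_{j\geq 1}c_jq^j$ be a newform as in Lemma \ref{lem-newform}, of level $N$. We regard its coefficients as integral elements of $\overline{\Q}_p$, with $c_1=1$. Let $\psi\colon X_0(n^2)\to X_0(N)\to A_f$ be the natural map over $\Q$ with $\psi(\infty)=0$. There is an invariant differential $\omega$ on $A_f$ over $\overline{\Q}_p$ with $\psi^*\omega=f\,dq/q$. Let $\log_\omega\colon A_f(\overline{\Q}_p)\to\overline{\Q}_p$ be the corresponding logarithm, which is a group homomorphism. By Proposition \ref{prop-cusp} and the N\'eron mapping property, $\psi$ maps the formal neighbourhood of $\infty$ to the formal group of $A_f$ over $\Z_p$. Therefore
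\[
\log_\omega\psi(z(w))=\sum_{j\geq 1}\frac{c_j}{j}\,w^j\qquad\text{for } 0<|w|<1.
\]
The trace of $\psi(z(\zeta^bt))$ from $L$ to $\Q$ is a torsion point, by Theorem \ref{thm-rank}. So its logarithm vanishes, that is,
\[
\sum_{a\in(\Z/n\Z)^\times}\ \sum_{j\geq 1}\frac{c_j}{j}\,\zeta^{abj}\sigma_a(t)^j=0\qquad\text{for all } b\in\Z/n\Z.
\]
Multiply by $\zeta^{-b}$ and sum over $b$. Only the terms with $aj\equiv 1\bmod n$ survive, and we obtain
\[
\sum_{\gcd(j,n)=1}\frac{c_j}{j}\,\sigma_j^{-1}(t)^j=0.
\]
The term with $j=1$ is $t$. Every other term has absolute value at most $|t|^j<|t|$, because $p\nmid j$. This is a contradiction.
\end{proof}

\section{Curves with ordinary reduction}\label{sec-ord}

In this section we prove Theorem \ref{thm-ord}. Throughout, $p\geq 7$ and $\pi=\zeta_p-1$.

\begin{lemma}\label{lem-kummer}
Let $k\in\{2,4\}$, and let $\beta\in\Q(\zeta_p)^\times$ generate the $p$-th power of a fractional ideal. If $\beta\equiv 1\bmod\pi^{p-k}$, then $\beta\equiv 1\bmod\pi^{p-k+1}$.
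\end{lemma}

\begin{proof}
Put $i=p-k$. Let $S$ be the group of elements of $\Q(\zeta_p)^\times$ that generate the $p$-th power of an ideal, taken modulo $p$-th powers. There is a Galois-equivariant exact sequence
\[
1\longrightarrow U/U^p\longrightarrow S\longrightarrow\operatorname{Cl}[p]\longrightarrow 1.
\]
Since $B_2=1/6$ and $B_4=-1/30$, Theorem \ref{thm-herbrand} gives $S^{(i)}=0$. Choose integers $n_a\equiv -a^{-i}\bmod p$, and put $\beta'=\prod_{a=1}^{p-1}\sigma_a(\beta)^{n_a}$. The class of $\beta'$ lies in $S^{(i)}$, so $\beta'=\gamma^p$ for some $\gamma\in\Q(\zeta_p)$.

Write $\beta\equiv 1+c\pi^i\bmod\pi^{i+1}$ with $c\in\Z$. As $\sigma_a(\pi)\equiv a\pi\bmod\pi^2$ and $\sum_a n_aa^i\equiv 1\bmod p$, we also have $\beta'\equiv 1+c\pi^i\bmod\pi^{i+1}$. In particular $\gamma\equiv 1\bmod\pi$, so $\beta'=\gamma^p\equiv 1\bmod\pi^p$. Since $i<p$, it follows that $p\mid c$.
\end{proof}

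\begin{prop}\label{prop-poly}
Let $L$ be a number field of degree prime to $p$ in which $p$ is totally ramified, and let $\pp$ be the prime above $p$. Let $E/L$ be an elliptic curve with good ordinary reduction $\Et/\F_p$ at $\pp$, and suppose that $E[p]\subseteq E(L)$. Let $Q\in E[p]$ have non-zero reduction $\widetilde Q$, and let $D$ be a non-zero invariant derivation on $\Et$. Then, for $k=2$ and $k=4$, the function
\[
\phi\colon\F_p^\times\longrightarrow\F_p,\qquad \phi(u)=(D^{p-2-k}x)(u\widetilde Q),
\]
is given by a polynomial of degree at most $k+1$.
\end{prop}

\begin{proof}
Note that $\zeta_p\in L$. Fix a Weierstrass model over $L$ that is minimal at $\pp$. Let $M$ generate the kernel of reduction in $E[p]$, and put
\[
g(R)=x(R)-x(M)\in L^\times\qquad\text{for } R\in E[p]\setminus\langle M\rangle.
\]
We extend $g$ multiplicatively to integral combinations of such points. Let $r=p-2-k$. For each integer $u$ with $1\leq u\leq p-3-k$, define
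\[
\xi_u=([M]-1)^{r}\,([Q]-1)^{k+2}\,[uQ]\in\Z[E[p]],\qquad \alpha_u=g(\xi_u)\in L^\times.
\]
The range of $u$ ensures that the support of $\xi_u$ avoids $\langle M\rangle$. A change of model multiplies $g$ by a constant, and $\xi_u$ has degree zero. Hence $\alpha_u$ does not depend on the model.

\smallskip
\emph{Step 1: we have $p\mid\ord_\lambda(\alpha_u)$ for every prime $\lambda\neq\pp$ of $L$.}
By Lemma \ref{lem-semistable}, over $L_\lambda$ the curve $E$ either has good reduction or is a Tate curve. In the first case $E[p]$ injects into the reduction. So all the $g(R)$ are units in a minimal model, and $\ord_\lambda(\alpha_u)=0$.

In the second case we use the Tate model. Let $w\in L_\lambda^\times$ represent a non-zero point of $E[p]$. If some $q^iw^{\pm 1}$ is a unit, then it is a primitive $p$-th root of unity, and $1-q^iw^{\pm1}$ is a unit as well. Hence $\ord_\lambda\theta(w)$ depends only on $\ord_\lambda(w)$. For $R\notin\langle M\rangle$, the points $R$ and $R\pm M$ are non-zero. So \eqref{eq-theta} shows that $\ord_\lambda g(R)$ depends only on the class of $R$ in the group $C=E[p]/\mu_p$, which has order $p$.

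Therefore $\ord_\lambda(\alpha_u)$ is the value of a linear form $\Z[C]\to\Z$ at the image of $\xi_u$. Since $r+k+2=p$, this image lies in the $p$-th power of the augmentation ideal. That power is contained in $p\Z[C]$, because $\F_p[C]\cong\F_p[X]/(X^p)$.

\smallskip
\emph{Step 2: the expansion of $\alpha_u$ at $\pp$.}
Let $\OO$ be the ring of integers of $L_\pp$, let $T$ be the usual parameter of the formal group, and put $t=T(M)$. The formal group has height one, so $t/\pi$ is a unit of $\OO$. Rescaling $D$ does not affect the statement, so we may take it to be the reduction of the invariant derivation of $E$ with $(DT)(0)=1$. Translation by $M$ is an automorphism $\tau$ of $\OO[[T]]$, and
\[
\tau h\equiv h+t\,Dh\pmod{t^2}\qquad\text{for all } h\in\OO[[T]].
\]
Consequently, for $i\geq 1$,
\begin{equation}\label{eq-step}
\frac{\tau(1+t^ih)}{1+t^ih}\equiv 1+t^{i+1}Dh\pmod{t^{i+2}}.
\end{equation}
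Let $R\in E[p]\setminus\langle M\rangle$. It has non-zero reduction, so the translate of $x$ by $R$ is a power series $x_R\in\OO[[T]]$. As $x(M)^{-1}\equiv t^2\bmod t^3$, we have
\[
\frac{x_R-x(M)}{-x(M)}\equiv 1-t^2x_R\pmod{t^3}.
\]
Apply \eqref{eq-step} $r$ times, and set $T=0$. Since $r\geq 1$, the constant $-x(M)$ cancels, and we find
\[
g\big(([M]-1)^r[R]\big)\equiv 1-t^{p-k}(D^rx)(R)\pmod{t^{p-k+1}}.
\]
Put $\Delta\phi(u)=\phi(u+1)-\phi(u)$. It follows that $\alpha_u=1+\pi^{p-k}\gamma_u$, where $\gamma_u\in\OO$ reduces to a non-zero constant times $\Delta^{k+2}\phi(u)$.

\smallskip
\emph{Step 3: conclusion.}
Let $d=[L:\Q(\zeta_p)]$, and let $\beta_u$ be the norm of $\alpha_u$ to $\Q(\zeta_p)$. By Steps 1 and 2, the element $\beta_u$ generates the $p$-th power of an ideal, and
\[
\beta_u\equiv 1+\pi^{p-k}\Tr(\gamma_u)\pmod{\pi^{p-k+1}}.
\]
Since $L_\pp/\Q_p(\zeta_p)$ is totally ramified of degree $d$, we have $\Tr(\gamma_u)\equiv d\gamma_u\bmod\pp$. As $p\nmid d$, Lemma \ref{lem-kummer} shows that $\Delta^{k+2}\phi(u)=0$ for $1\leq u\leq p-3-k$. Therefore $\phi$ agrees on $1,\ldots,p-1$ with the polynomial of degree at most $k+1$ that interpolates its first $k+2$ values. (For $p=7$ and $k=4$ the range of $u$ is empty, and the conclusion is automatic.)
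\end{proof}

We now show that no elliptic curve in characteristic $p$ satisfies the conclusion of Proposition \ref{prop-poly}.

\begin{prop}\label{prop-charp}
Let $E$ be an elliptic curve over $\overline{\F}_p$, let $Q\in E$ have order $p$, and let $D$ be a non-zero invariant derivation on $E$. Then, for at least one $k\in\{2,4\}$, the function $u\mapsto(D^{p-2-k}x)(uQ)$ on $\F_p^\times$ is not given by a polynomial of degree at most $k+1$.
\end{prop}

\begin{proof}
Suppose that both functions are given by such polynomials. Unless otherwise indicated, $u$ and $w$ run over $\F_p^\times$. Recall that $\sum_u u^i=0$ whenever $p-1\nmid i$.

Let $T$ be a uniformizer at the origin $O$. Let $f_u$ be the function with divisor $p(uQ)-p(O)$, normalized by $(T^pf_u)(O)=1$. For $u\neq w$, Weil reciprocity states that the product of the tame symbols of $f_u$ and $f_w$ is $1$. The symbol at $O$ is $-1$, so $f_u(wQ)^p=-f_w(uQ)^p$. Since the characteristic is $p$, we get
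\begin{equation}\label{eq-skew}
f_u(wQ)=-f_w(uQ).
\end{equation}
This also holds for $u=w$, when both sides vanish.

The differential $df_1/f_1$ is regular, because the divisor of $f_1$ is divisible by $p$. It is non-zero, since otherwise $f_1$ would be a $p$-th power and $(Q)-(O)$ would be principal. So we may rescale $D$ to have $Df_1=f_1$. For $1\leq u\leq p-1$, the function $f_u/f_1^u$ is a $p$-th power, and hence $Df_u=uf_u$. Thus $1,f_1,\ldots,f_{p-1}$ are eigenvectors of $D$ with distinct eigenvalues, and they form a basis of the Riemann--Roch space of $p(O)$.

Write $x=c_0+\sum_u c_uf_u$. For $0\leq i\leq p-3$, the function $D^ix$ has a pole of exact order $i+2<p$ at $O$. Comparing coefficients of $T^{-p}$ gives $\sum_u u^ic_u=0$ for these $i$. These are $p-2$ independent linear conditions on $p-1$ unknowns, so $c_u=cu$ for a constant $c$. Therefore
\begin{equation}\label{eq-expand}
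D^i(x-c_0)=c\sum_u u^{i+1}f_u\qquad\text{for all } i\geq 0.
\end{equation}

Let $k\in\{2,4\}$ and $0\leq i\leq p-4-k$. Using $\sum_u u^{-k}=0$, then \eqref{eq-expand} and \eqref{eq-skew}, and then \eqref{eq-expand} again, we obtain
\begin{align*}
\sum_u u^{-k}(D^ix)(uQ)&=c\sum_{u,w}u^{-k}w^{i+1}f_w(uQ)
=-c\sum_{u,w}w^{i+1}u^{p-1-k}f_u(wQ)\\
&=-\sum_w w^{i+1}(D^{p-2-k}x)(wQ)=0.
\end{align*}
The last equality holds because, by assumption, the summand is a polynomial in $w$ without constant term and of degree at most $i+k+2\leq p-2$.

For even $i\leq p-3$, the function $D^ix$ is a polynomial in $x$ of exact degree $i/2+1$. Put $s=(p-1)/2$ and $x_u=x(uQ)$. The identities above, together with $\sum_u u^{-k}=0$, give
\begin{equation}\label{eq-moments}
\sum_{u=1}^{s}u^{-k}x_u^{\,j}=0\qquad\text{for } k\in\{2,4\}\text{ and } 0\leq j\leq s-1-k/2.
\end{equation}
The elements $x_1,\ldots,x_s$ are distinct. Hence the vectors $(r_u)_{1\leq u\leq s}$ with $\sum_{u=1}^s r_ux_u^{\,j}=0$ for $0\leq j\leq s-3$ form a space of dimension two. By \eqref{eq-moments}, this space contains $(u^{-4})$, $(u^{-2})$, and $(u^{-2}x_u)$. The first two vectors are independent. So $x_u=Au^{-2}+B$ for some constants $A$ and $B$, and $A\neq 0$ because the $x_u$ are distinct.

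After a change of variables, we may assume that $E$ is given by
\[
y^2=x^3+a_2x^2+a_4x+a_6
\]
and that $x(uQ)=u^{-2}$ for all $u$. Then $x(2uQ)=x(uQ)/4$. By the duplication formula, every root of $X^s-1$ satisfies
\[
\frac{X^4-2a_4X^2-8a_6X+a_4^2-4a_2a_6}{4(X^3+a_2X^2+a_4X+a_6)}=\frac X4.
\]
Thus $X^s-1$ divides $a_2X^3+3a_4X^2+9a_6X+4a_2a_6-a_4^2$. Since $s\geq 3$, this forces $a_4=a_6=0$. Then $E$ is singular, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ord}]
Suppose that $E[p]\subseteq E(L)$. The group $\Et[p]$ has $p>4$ points, so $E$ has good reduction above $p$ by Lemma \ref{lem-semistable}. Now Proposition \ref{prop-poly} contradicts Proposition \ref{prop-charp}.
\end{proof}

\section{Proof of the main theorem}\label{sec-main}

If $K(E[n])=\Q(\zeta_n)$, then $K\subseteq\Q(\zeta_n)$. We may then regard $E$ as a curve over $\Q(\zeta_n)$ whose $n$-torsion points are all rational.

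\begin{proof}[Proof of Theorem \ref{thm-main}]
The examples in the introduction show that $n=2,3,4,5$ occur. Conversely, let $n\geq 6$, and suppose that $E[n]\subseteq E(\Q(\zeta_n))$. Theorem \ref{thm-small} excludes $n=6,8,10$. For odd $p$ we have $\Q(\zeta_{2p^k})=\Q(\zeta_{p^k})$. So we may assume that $n=p^k\geq 7$ and $n\neq 8$.

The prime $p$ is totally ramified in $\Q(\zeta_n)$. By Propositions \ref{prop-mult} and \ref{prop-ss}, the curve $E$ has potentially good ordinary reduction above $p$. By Lemma \ref{lem-semistable}, the reduction is good, and $\Et(\F_p)$ contains a point of order $p^k$. Hasse's bound gives $p^k\leq(1+\sqrt p)^2$. Since $p^k\geq 7$, this forces $k=1$. But then $n=p\geq 7$, which contradicts Theorem \ref{thm-ord} for $L=\Q(\zeta_p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
The first statement is Theorem \ref{thm-main} for $n=p$, because the complement of the cusps in $X(p)$ is a fine moduli space. For the second, suppose that $E/\Q(\zeta_p)$ has three Galois-stable subgroups of order $p$. Then Galois acts on $E[p]$ by scalars of determinant $1$, that is, through a character with values in $\{\pm 1\}$. The twist of $E$ by this character has all its $p$-torsion rational over $\Q(\zeta_p)$, contrary to Theorem \ref{thm-main}.
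\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-other}]
Suppose that $E[n]\subseteq E(\Q(\zeta_n))$. We have $n\geq 6$, and $\Q(\zeta_n)$ has a single prime above $p$, whose residue field has $p^{\varphi(m)}$ elements. By Propositions \ref{prop-mult} and \ref{prop-ss}, and Lemma \ref{lem-semistable}, the curve $E$ has good ordinary reduction there, and the $m^2p^k$ points of $\Et[n]$ are rational over the residue field. Hasse's bound gives $m^2p^k\leq(1+p^{\varphi(m)/2})^2$, contrary to the hypothesis.
\end{proof}

\end{document}
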